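\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\stab}{\mathrm{stab}}

\begin{document}

\title[Thompson groups for a dendrite]{Thompson groups for a dendrite and torsion-free simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define Thompson-like groups of rearrangements of a dendrite, with a prescribed action at the branch points.  We give conditions under which their commutator subgroups are finitely presented and simple, and we show that all of their torsion comes from the prescribed action.  Using these groups and the recent solution of the Boone--Higman conjecture, we prove that a finitely generated group embeds into a torsion-free finitely presented simple group if and only if it is torsion-free and has solvable word problem.
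\end{abstract}

\maketitle

\section{Introduction}

Thompson's groups $T$ and $V$ were the first infinite groups known to be both finitely presented and simple, and they remain the model for most constructions of such groups.  Belk and Forrest showed that this model is not tied to the circle or the Cantor set.  In~\cite{basilica} they constructed a finitely generated, virtually simple group $T_B$ acting on the basilica Julia set, and in~\cite{rearrangement} they extended the construction to many other fractals.  One would like to know what new simple groups can be obtained by changing the fractal.  The basilica itself has two drawbacks in this regard: $T_B$ is not finitely presented~\cite{witzel-zaremsky}, and it has torsion of every order, since it contains~$T$.

The main question about the size of the class of finitely presented simple groups has been the conjecture of Boone and Higman~\cite{boone-higman}, which asserts that every finitely generated group with solvable word problem embeds into one of them.  This was proved for hyperbolic groups in~\cite{bbmz}, and in general in the recent preprint~\cite{openai}.  These theorems give no control over torsion.  Indeed, the usual targets for such embeddings, such as the twisted Brin--Thompson groups~\cite{belk-zaremsky}, contain~$V$ and hence every finite group.

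Torsion-free finitely presented simple groups are much scarcer.  The examples that we know of are lattices acting on two-dimensional complexes, beginning with those of Burger and Mozes~\cite{burger-mozes}, and groups acting on the line, beginning with those of Hyde and Lodha~\cite{hyde-lodha}.  Groups of the first kind do not contain $\Z^3$, and groups of the second kind have only left-orderable subgroups.

In this paper we define Thompson-like groups that act on a dendrite, and we use them to show that torsion is never needed.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group with solvable word problem.  Then $G$ embeds into a finitely presented simple group that has an element of prime order $p$ only if $G$ does.  In particular, if $G$ is torsion-free, then $G$ embeds into a torsion-free finitely presented simple group.
\end{theorem}

Since finitely presented simple groups have solvable word problem, this characterizes the finitely generated subgroups of torsion-free finitely presented simple groups.  Our proof uses the theorem of~\cite{openai} as a black box, and only in the last section.  Everything before that section is independent of it.

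The proof has two parts.  First, we associate a group $D_H$ of rearrangements of a dendrite to each highly transitive permutation group~$H$, which prescribes how the branches at a branch point may be permuted.  A dendrite has no circles to rotate, so any torsion in $D_H$ must come from~$H$.  Moreover, branch points are dense in every arc, and this removes the long incompressible chains that prevent $T_B$ from being finitely presented.  The closest earlier constructions are Tarocchi's rearrangement groups of dendrites with finite branching~\cite{tarocchi}, and the uncountable kaleidoscopic groups of Duchesne, Monod, and Wesolek~\cite{dmw}.  The group $D_H$ plays the role that twisted Brin--Thompson groups play in~\cite{belk-zaremsky,zaremsky}.

Second, we construct a suitable group $H$, starting from an arbitrary finitely presented simple group $X$ that contains $G*\Z*\Z$.  It is a group of automorphisms of a free product, acting on a set of homomorphisms.  This idea comes from work of Belk, Fournier-Facio, Hyde, and Zaremsky~\cite{bfhz}, but their automorphisms use the elements of $X$ as constants, and so they inherit the torsion of~$X$.  We replace the constants by infinitely many variables, which are permuted by copies of Thompson's group~$F$.

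This paper is organized as follows.  Section~2 defines the group $D_H$, and Section~3 describes its torsion.  In Section~4 we prove that the commutator subgroup of $D_H$ is simple, and in Section~5 we prove that it is finitely presented.  In Section~6 we construct the group~$H$, and in Section~7 we study its action.  Section~8 completes the proof of Theorem~\ref{thm:main}.

\bigskip
\section{Rearrangements of the Dendrite}

Throughout Sections 2--5, let $H$ be a group acting faithfully on a countably infinite set $S$ of \newword{colors}.  We assume that the action is \newword{highly transitive}, i.e.\ transitive on $n$-tuples of distinct colors for every~$n$.  We write $H_A$ for the pointwise stabilizer of a set $A\subseteq S$.  Fix two colors $0$ and $1$, and an element $\eta\in H$ that exchanges them.

A \newword{colored tree} is a finite nonempty tree $Y$ with oriented edges, in which each edge has a color at each of its endpoints, and the edges at any one vertex have different colors there.  For each vertex $v$ and each color not used at~$v$, we attach to $v$ a \newword{ray} of that color.  The edges and rays are the \newword{cells} of~$Y$.  Thus there is exactly one cell of each color at each vertex.

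We can \newword{subdivide} a cell by inserting a new vertex $m$, called its \newword{center}:
\begin{enumerate}
\item An edge from $u$ to $v$ is replaced by an edge from $m$ to $u$ and an edge from $m$ to~$v$.  These have colors $0$ and $1$ at $m$, respectively.
\item A ray at $u$ is replaced by an edge from $m$ to $u$, which has color $0$ at~$m$.
\end{enumerate}
In both cases the colors at the old vertices are inherited, and $m$ receives rays of all the remaining colors.  A \newword{subdivision} of $Y$ is the result of finitely many such steps.  The vertices of the subdivisions of $Y$ are called \newword{nodes}, and form a set~$N(Y)$.

We identify each cell with the set of nodes that eventually appear inside it.  These nodes have \newword{addresses}, which are finite words over~$S$.  The center $m$ has the empty address, and the node with address $w$ in the cell of color $s$ at $m$ has address~$sw$.

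Let $Y_0$ be the colored tree with one vertex, and let $N=N(Y_0)$.  Any two cells of subdivisions of $Y_0$ are nested or disjoint.  The subdivisions of $Y_0$ approximate a dendrite whose branch points are the nodes, though we will only need the set~$N$.

Any finite set of nodes lies in a single subdivision, so it makes sense to say that one node lies between two others.  There is always a node between two distinct nodes.  Removing a node $v$ separates the other nodes into \newword{branches}, one for each color at~$v$.  We will use the following two facts.
\begin{enumerate}
\item[(B1)] A branch that does not contain $v$ lies in a single branch at~$v$.
\item[(B2)] A branch that is disjoint from some branch at $v$ does not contain~$v$.
\end{enumerate}
For (B2), a branch at $w$ that contains $v$ also contains every branch at $v$ except the one leading to~$w$, and it meets that one in the nodes between $v$ and~$w$.

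\begin{definition}
An \newword{isomorphism} $Y\to Y'$ of colored trees is specified by the following data:
\begin{enumerate}
\item An isomorphism $f$ of the underlying unoriented trees.
\item For each vertex $v$, an element $h_v\in H$ that takes the color of each edge $e$ at $v$ to the color of $f(e)$ at~$f(v)$.
\item For each edge $e$, an integer $k_e$, which is even if and only if $f$ preserves the orientation of~$e$.
\end{enumerate}
We identify the isomorphism with the following bijection $N(Y)\to N(Y')$.  Vertices are mapped by~$f$.  The ray of color $s$ at $v$ is mapped to the ray of color $h_v(s)$ at $f(v)$, preserving addresses.  The edge $e$ is mapped to $f(e)$, center to center, by the rule $sw\mapsto \eta^{k_e}(s)\,w$.
\end{definition}

Compositions and inverses of isomorphisms are isomorphisms.  If we subdivide a cell of $Y$ and its image in~$Y'$, the same bijection is again an isomorphism.  The new vertex has $h_m=\eta^{k_e}$ in the case of an edge and $h_m=1$ in the case of a ray, and the new edges have $k=0$.

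\begin{definition}
A \newword{rearrangement} $N(Y)\to N(Y')$ is an isomorphism from a subdivision of $Y$ to a subdivision of~$Y'$.  We let $D=D_H$ denote the set of rearrangements $N\to N$.
\end{definition}

By passing to common subdivisions, we see that compositions of rearrangements are rearrangements, so $D$ is a group.  It preserves betweenness.  If $g\in D$ fixes a node~$v$, then $g$ permutes the branches at $v$ by an element of~$H$, which we call its \newword{local action} at~$v$.

\begin{example}
The automorphism group of $Y_0$ is a copy of $H$ in $D$, which permutes the rays at the root.  For another example, subdivide a ray of $Y_0$, and then subdivide either the new edge or one of the new rays.  Both results are paths with three vertices, so they are isomorphic.  An isomorphism that fixes the root slides nodes along an arc, much like a generator of Thompson's group~$F$.
\end{example}

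A \newword{partition} is a rearrangement $N(Y)\to N$, considered up to precomposition with isomorphisms.  Its vertices and cells are the images of those of~$Y$.  Each cell comes with addresses, which are well defined for a ray, and well defined up to the action of $\eta$ on the first letter for an edge.  A partition is determined by its vertices and addressed cells.

The group $D$ acts on partitions.  The stabilizer of a partition is the automorphism group of its colored tree, and partitions with isomorphic colored trees lie in the same orbit.  We can subdivide the cells of a partition.  Every partition has a subdivision in common with~$Y_0$, and therefore any finitely many partitions have a common subdivision.  The reverse of subdividing a cell with center $v$ is called a \newword{contraction} at~$v$.

\begin{lemma}\label{lem:contract}
Let $\cP$ be a partition with at least two vertices.
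\begin{enumerate}
\item There is a contraction of $\cP$ at $v$ if and only if $v$ has degree one or two.  It changes only the cells incident on~$v$.
\item Given contractions of $\cP$ at distinct vertices, they can be performed simultaneously if and only if no two of these vertices are adjacent.  The result is then unique.
\end{enumerate}
\end{lemma}
\begin{proof}
A newly inserted center has degree one or two, and the centers of different cells are not adjacent.  Conversely, suppose that $v$ has degree one or two.  Apply an isomorphism that orients the edges at $v$ away from $v$ and gives them the color~$0$, or the colors $0$ and~$1$.  The resulting colored tree is obtained from a smaller one by subdividing a cell with center~$v$.

Every contraction at $v$ arises in this way from an isomorphism whose data are trivial except at $v$ and on the edges at~$v$, since the remaining data define an isomorphism of the smaller tree.  For pairwise non-adjacent vertices, these data involve disjoint sets of vertices and edges, so they can be combined.  The result is unique because its addressed cells are prescribed.
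\end{proof}

In particular, any single node is the vertex set of a partition, and so is any set of three nodes with one between the other two.  To see this, start with a partition whose vertices include the given nodes, and contract other vertices for as long as possible.

\bigskip
\section{Torsion}

\begin{proposition}\label{prop:torsionD}
If $D$ has an element of prime order $p$, then so does~$H$.
\end{proposition}
\begin{proof}
Let $g\in D$ have order~$p$.  We first show that $g$ fixes a node.  Consider the finite tree spanned by an orbit of~$g$, whose vertices are the nodes of the orbit together with the branch points of this tree.  If $g$ fixes no node, then it reverses an edge of this tree, and hence reverses the linear order on the nodes of some arc.

Represent $g$ by an isomorphism between subdivisions of $Y_0$, with the ends of this arc among the vertices of the domain.  The first end precedes its image and the last end follows its image.  So the domain has an edge $e$ on the arc whose first endpoint precedes its image and whose second endpoint follows its image.  Then the cells $e$ and $g(e)$ overlap, so they are nested.  Since $g$ has finite order, $g(e)=e$.  But then $g$ fixes the center of~$e$, a contradiction.

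Now let $v$ be a fixed node, and let $w$ be a node that is moved.  The paths from $v$ to the nodes $g^i(w)$ have a maximal common initial segment, whose last node $u$ is fixed by~$g$.  The nodes $g^i(w)$ lie in more than one branch at~$u$.  Hence the local action of $g$ at $u$ is nontrivial, and so it has order~$p$.
\end{proof}

\bigskip
\section{The Commutator Subgroup}

Let $\Gamma=[D,D]$.  For a branch $R$, let $D(R)$ be the group of elements of $D$ supported in~$R$.  Note that the complement of a branch $R$ is contained in a branch at any node of~$R$.  Thus the pointwise stabilizer of $R$ lies in some $D(R')$.

\begin{lemma}\label{lem:disjoint}
Let $Z$ be a flag complex whose vertices are labeled by branches, with every branch occurring as a label, and with two vertices adjacent if and only if their labels are disjoint.  Then $Z$ is connected and simply connected.
\end{lemma}
\begin{proof}
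Fix a node $o$.  Let $z$ be a vertex labeled by a branch at~$v$, and let $z'$ and $z''$ be neighbors of~$z$.  By (B1) and (B2), each of the three labels lies in a single branch at~$v$.  Hence there is a branch at $v$ that is disjoint from all three and does not contain~$o$.  It follows that every vertex is adjacent to one whose label avoids~$o$, and that every loop can be homotoped, one vertex at a time, to a loop whose labels avoid~$o$.  By~(B1), any finitely many branches that avoid $o$ are disjoint from some branch at~$o$, so the corresponding vertices have a common neighbor.
\end{proof}

\begin{lemma}\label{lem:swap}
If $R$ and $R'$ are disjoint branches, then there is an element $g\in D$ that maps $R$ to $R'$ and fixes pointwise a branch disjoint from both.
\end{lemma}
\begin{proof}
Let $R$ and $R'$ be branches at $v$ and~$v'$.  If $v=v'$, take a partition whose only vertex is~$v$, and use an element of $H$ that exchanges the two colors and fixes a third.  Otherwise, take a partition with vertices $v,u,v'$, where $u$ is between $v$ and~$v'$.  By~(B2), both $R$ and $R'$ are rays of this partition.  By high transitivity, the partition has an automorphism that exchanges $v$ with $v'$, maps $R$ to $R'$, and fixes a ray at~$u$.
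\end{proof}

\begin{lemma}\label{lem:generate}
The subgroups $D(R)$ generate $D$, and each of them surjects onto $D/\Gamma$.  Moreover, $\Gamma$ acts transitively on branches.
\end{lemma}
\begin{proof}
Let $D^0$ be the subgroup generated by all of the~$D(R)$.  By Lemmas~\ref{lem:disjoint} and~\ref{lem:swap}, $D^0$ acts transitively on branches.  So it suffices to show that $g\in D^0$ whenever $g$ preserves a ray $R$ of~$Y_0$.  Such a $g$ fixes the root, and the map $g'$ that agrees with $g$ on $R$ and with the identity elsewhere is a rearrangement.  Since $g'\in D(R)$ and $g^{-1}g'$ fixes $R$ pointwise, we have $g\in D^0$.

The subgroups $D(R)$ are conjugate and generate $D$, so each surjects onto $D/\Gamma$.  Hence $D=\Gamma\,D(R)$, and since $D(R)$ preserves $R$, the group $\Gamma$ is transitive on branches.
\end{proof}

\begin{theorem}\label{thm:simple}
The group $\Gamma$ is simple.
\end{theorem}
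\begin{proof}
As in~\cite{basilica}, we use Epstein's double commutator argument~\cite{epstein}.  Let $E$ be a nontrivial normal subgroup of $\Gamma$, and let $f\in E$ move a node~$v$.  Let $R$ be a branch at $v$ that contains neither $f(v)$ nor $f^{-1}(v)$, so that $f(R)$ is disjoint from~$R$.  For any $a,b\in\Gamma\cap D(R)$ we have
\[
[a,b] \;=\; \bigl[\,[a,f],b\,\bigr]\;\in\; E,
\]
where $[a,b]=aba^{-1}b^{-1}$.  Choose disjoint branches $R_1,R_2,R_3$ inside~$R$.  Given $a,b\in D(R_1)$, there are $a'\in D(R_2)$ and $b'\in D(R_3)$ with $aa',bb'\in\Gamma$, and then $[a,b]=[aa',bb']\in E$.  Since $\Gamma$ is transitive on branches, $E$ contains the subgroup $E_0$ generated by the commutator subgroups of all the groups~$D(R')$.

The subgroup $E_0$ is normal in $D$, and each $D(R')$ has abelian image in $D/E_0$.  If $R'$ and $R''$ are disjoint, then Lemma~\ref{lem:swap} shows that $D(R')$ and $D(R'')$ are conjugate inside some larger group $D(R''')$, so they have the same image.  By Lemma~\ref{lem:disjoint}, all of the groups $D(R')$ have the same image.  Hence $D/E_0$ is abelian, and $E=\Gamma$.
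\end{proof}

\bigskip
\section{Finite Presentations}

In this section we prove the following theorem.

\begin{theorem}\label{thm:dendrite}
Suppose that $H$ is finitely presented, and that $H_A$ is finitely generated for every finite set $A\subset S$.  Then $\Gamma=[D_H,D_H]$ is a finitely presented simple group that contains a copy of each point stabilizer~$H_s$.  It has an element of prime order $p$ only if $H$ does.
\end{theorem}

We assume these hypotheses for the rest of the section.  We begin with $D$ itself, using a version of the cube complexes of~\cite{farley} and~\cite{rearrangement}.

\begin{proposition}\label{prop:Dfp}
The group $D$ is finitely presented.
\end{proposition}
\begin{proof}
Let $K$ be the cube complex with a vertex for each partition, and a cube for each partition together with a finite set of its cells.  The corners of this cube are obtained by subdividing some of the given cells.  Any two partitions have a common subdivision, so $K$ is connected.  If $\cQ$ is a subdivision of~$\cP$, then any two sequences of subdivisions from $\cP$ to $\cQ$ insert the same nodes, so they differ by exchanging consecutive independent steps.  Thus the corresponding paths are homotopic in~$K$.  Since the vertices of any loop have a common subdivision, it follows that $K$ is simply connected.

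The number of vertices of a partition defines a Morse function on~$K$.  Let $\cP$ be a partition with $n\geq 25$ vertices.  By Lemma~\ref{lem:contract}, its descending link is the flag complex whose vertices are the contractions of~$\cP$, with two contractions joined when their centers are distinct and non-adjacent.  More than $n/2$ vertices of $\cP$ have degree at most two, and each contraction rules out at most three centers.  So any four vertices of the link have a common neighbor.  Hence the link is connected, loops of length at most four are null-homotopic, and longer loops can be shortened.  By the Morse lemma~\cite{bestvina-brady}, the subcomplex $K'$ spanned by the partitions with at most $24$ vertices is simply connected.

By high transitivity, $D$ has finitely many orbits of cubes in~$K'$.  The stabilizer of a cube is the group of automorphisms of a colored tree that preserve a finite set of cells.  It has a normal subgroup of finite index of the form
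\[
\prod_v H_{A_v} \;\times\; \prod_e C_e,
\]
where $v$ ranges over the vertices, $e$ ranges over the edges, each $A_v$ is finite, and each $C_e$ is cyclic.  In particular, all stabilizers are finitely generated.  By Brown's theorem~\cite{brown}, $D$ is obtained from the free product of finitely many vertex stabilizers and a finitely generated free group by adding finitely many relations.  Therefore $D$ has a presentation with finitely many generators, whose relations are those of finitely many subgroups $H_{A_v}$ together with finitely many others.

The groups $H_{A_v}$ need not be finitely presented.  However, if we contract all of the vertices other than~$v$, we obtain a one-vertex partition with the same addressed rays in the colors outside~$A_v$.  Its stabilizer is a conjugate of $H$ that contains~$H_{A_v}$.  Since $H$ is finitely presented, all relations of $H_{A_v}$ follow from finitely many relations that hold in~$D$.
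\end{proof}

The subgroup $\Gamma$ may have infinite index, so a further argument is needed.  The following lemma is in the spirit of the results on kernels in right-angled Artin groups in~\cite{bestvina-brady} and~\cite{mmv}.

\begin{lemma}\label{lem:kernel}
Let $D$ be any finitely presented group, and let $\pi\colon D\to\Z^r$ be an epimorphism.  Suppose that $D$ acts on a connected, simply connected simplicial complex~$Z$, and that each vertex $z$ is assigned a homomorphism $\sigma_z\colon\Z^r\to D$ with the following properties:
\begin{enumerate}
\item $\pi\circ\sigma_z$ is the identity, and $\sigma_{gz}=g\sigma_zg^{-1}$ for all $g\in D$.
\item If $z$ and $z'$ are adjacent, then the images of $\sigma_z$ and $\sigma_{z'}$ commute.
\end{enumerate}
Then $\ker(\pi)$ is finitely presented.
\end{lemma}
\begin{proof}
Let $C$ be the Cayley complex of a finite presentation of~$D$.  Choose continuous equivariant maps $f\colon C\to Z$ and $\bar\pi\colon C\to\R^r$, where $D$ translates $\R^r$ by means of~$\pi$.  Choose also an equivariant function $x\colon C\to D$ for which $x^{-1}(1)$ has compact closure.  For $q\in C$, let $\lambda_z(q)$ be the barycentric coordinates of $f(q)$, and define
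\[
y(q) \;=\; \Bigl(\prod_z \sigma_z\bigl(-\lfloor\lambda_z(q)\,\bar\pi(q)\rfloor\bigr)\Bigr)\,x(q),
\]
where the floor is taken in each coordinate.  The nontrivial factors of the product commute, and their number is bounded.  The function $y$ is equivariant under $\ker(\pi)$, and $\pi\circ y$ is bounded.

If $q'$ is sufficiently close to $q$, then the vertices $z$ that are involved for either point span a simplex, and the corresponding floors differ by vectors $d_z$ with entries in $\{-1,0,1\}$.  Hence
\[
y(q)^{-1}y(q') \;=\; \Bigl(\prod_z \sigma_{x(q)^{-1}z}(d_z)\Bigr)\,x(q)^{-1}x(q').
\]
We may assume that $x(q)^{-1}q$ and $x(q)^{-1}q'$ lie in a fixed compact set, so the right side takes only finitely many values.  This remains true if we replace $y(q)$ by $y(q)\,\sigma(-\pi(y(q)))$, where $\sigma$ is a fixed one of the~$\sigma_z$.  We thus obtain a $\ker(\pi)$-equivariant function $y\colon C\to\ker(\pi)$ and a finite set $\Sigma\subset\ker(\pi)$, such that every point of $C$ has a neighborhood in which $y(q)^{-1}y(q')\in\Sigma$ for all $q$ and~$q'$.

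Let $\Lambda$ be the finitely presented group with generating set~$\Sigma$ and with those relations $ab=c$ that hold in~$D$.  Given a path in~$C$, subdivide it finely at points $q_0,\ldots,q_l$, and multiply the generators $y(q_{i-1})^{-1}y(q_i)$ in~$\Lambda$.  The product is unchanged by refinement and by homotopy, so it depends only on the endpoints.  Fix $q_0$, and apply this to a path from $q_0$ to $gq_0$ for each $g\in\ker(\pi)$.  By equivariance, we obtain a homomorphism $\ker(\pi)\to\Lambda$, whose composition with the natural map $\Lambda\to\ker(\pi)$ is conjugation by~$y(q_0)$.  Thus $\ker(\pi)$ is a retract of~$\Lambda$, and is finitely presented.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dendrite}]
By Proposition~\ref{prop:Dfp}, the abelian group $D/\Gamma$ is finitely generated.  Let $\pi\colon D\to\Z^r$ be the map onto its largest torsion-free quotient.  Every branch $R$ contains infinitely many disjoint branches.  So by Lemma~\ref{lem:generate}, any finite list of elements of $D/\Gamma$ can be lifted to commuting elements of~$D(R)$.  In particular, $\pi$ has a homomorphic section $\sigma\colon\Z^r\to D(R)$.

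Let $Z$ be the flag complex whose vertices are all such pairs $(R,\sigma)$, with two pairs adjacent when their branches are disjoint.  By Lemmas~\ref{lem:disjoint} and~\ref{lem:kernel}, $\ker(\pi)$ is finitely presented, and hence so is its finite-index subgroup~$\Gamma$.

The subgroup $H_s\leq D$ fixes a ray pointwise, so it has a conjugate in every~$D(R)$.  Choose $l\geq 1$ so that $l(D/\Gamma)$ is free abelian, and choose disjoint branches $R_0,\ldots,R_l$.  Let $\delta\colon H_s\to D$ be the product of conjugate embeddings into $D(R_1),\ldots,D(R_l)$.  Then the class $[\delta(h)]$ lies in $l(D/\Gamma)$ for each~$h$.  If $\sigma\colon l(D/\Gamma)\to D(R_0)$ is a homomorphism that lifts the inclusion, then $h\mapsto\delta(h)\,\sigma(-[\delta(h)])$ embeds $H_s$ into~$\Gamma$.  The remaining statements are Theorem~\ref{thm:simple} and Proposition~\ref{prop:torsionD}.
\end{proof}

\bigskip
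\section{Automorphisms of a Free Product}

In this section and the next we construct groups to which Theorem~\ref{thm:dendrite} applies.

\begin{theorem}\label{thm:action}
Let $G$ be a finitely presented group such that $G*\Z*\Z$ embeds into a finitely presented simple group~$X$.  Then there is a finitely presented group $H$, with a faithful, highly transitive action on a countably infinite set~$S$, such that:
\begin{enumerate}
\item The pointwise stabilizer of each finite subset of $S$ is finitely generated.
\item $G$ embeds into the stabilizer of a point.
\item $H$ has an element of prime order $p$ only if $G$ does.
\end{enumerate}
\end{theorem}

Let $B=X\times X$, and let $W=B\rtimes\langle\tau\rangle$, where $\tau$ is an involution that exchanges the two factors.  Then $B$ is perfect, and is a minimal normal subgroup of~$W$.  The conjugacy class of $\tau$ is
\[
\Omega \;=\; \{(x,x^{-1})\,\tau \mid x\in X\},
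\]
and $B$ acts transitively on $\Omega$ by conjugation, with stabilizers isomorphic to~$X$.  Since $\Omega$ generates $W$, we can choose $b_1,\ldots,b_k\in\Omega$ that generate~$W$.

Let $I$ be the disjoint union of $k$ copies of the set of dyadic rationals in $(0,1)$.  We refer to elements of $I$ as \newword{sites}, and we put $b(i)=b_j$ if $i$ lies in the $j$th copy.  Let $\Theta=F^k$ act on~$I$, with one copy of Thompson's group $F$ acting on each copy of the dyadics.  The group $\Theta$ is torsion-free and finitely presented, and it has finitely many orbits on $I^n$ for each~$n$.  The setwise stabilizer $\Theta_A$ of a finite set $A\subset I$ fixes $A$ pointwise, and is a finite product of copies of $F$ with only infinite orbits on $I\setminus A$.  See~\cite{cfp} for these properties of~$F$.

Now consider the free product
\[
\Phi \;=\; P * \bigl(\mathop{\ast}_{i\in I}\,\langle\tau_i\rangle\bigr), \qquad\text{where}\qquad P = G\times\langle\tau_0\rangle,
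\]
and where $\tau_0$ and the $\tau_i$ have order two.  (The index $0$ is not a site.)  For $J\subseteq I$, let $\Phi_J$ be the subgroup generated by $P$ and the $\tau_j$ with $j\in J$.  An element of $\Phi$ is \newword{even} if it involves an even number of the letters $\tau_0$ and~$\tau_i$ in total, and an element of $W$ is even if it lies in~$B$.

For a site $i$ and an element $u\in\Phi_{I\setminus i}$, let $\mu_i(u)$ be the automorphism of $\Phi$ that maps $\tau_i$ to $u^{-1}\tau_iu$ and fixes $\Phi_{I\setminus i}$ pointwise.  Then $\mu_i$ is an injective homomorphism, and
\begin{equation}\label{eq:conj}
\alpha\,\mu_i(u)\,\alpha^{-1} \;=\; \mu_i(\alpha(u))
\end{equation}
for every automorphism $\alpha$ that fixes $\tau_i$ and preserves $\Phi_{I\setminus i}$.  Let $M_J$ be the group generated by the $\mu_i(u)$ with $i\in J$ and $u\in\Phi_{J\setminus i}$, and let $M=M_I$.

If $\alpha\in M$ and $i$ is a site, then $\alpha(\tau_i)=w^{-1}\tau_iw$ for some $w$, which is unique up to left multiplication by~$\tau_i$.  Let $\epsilon_i(\alpha)\in\Z/2\Z$ count the letters $\tau_j$ of $w$ with $j\neq i$, including~$\tau_0$.  Since $M$ acts trivially on the abelianization of~$\Phi$, each $\epsilon_i$ is a homomorphism.  Let $M^+$ be the intersection of their kernels, and let $M_J^+=M_J\cap M^+$.  Note that $\mu_i(u)\in M^+$ if and only if $u$ is even.

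The group $\Theta$ acts on $\Phi$ by permuting the~$\tau_i$, and it normalizes~$M^+$.  We define
\[
H \;=\; M^+\rtimes\Theta \;\leq\; \mathrm{Aut}(\Phi).
\]

\begin{lemma}\label{lem:presentation}
For each finite $J\subset I$ the group $M_J$ is finitely presented, and $M$ is the colimit of the groups $M_J$ with $|J|\leq 4$.
\end{lemma}
\begin{proof}
Write $P_0=P$ and $P_j=\langle\tau_j\rangle$.  These groups are freely indecomposable and are not infinite cyclic.  For a free product of finitely many such groups, let $\mu_i(c)$ denote the automorphism that conjugates $P_i$ by an element $c$ of another factor.  By a theorem of Fouxe-Rabinovitch~\cite{fr} (see also~\cite{gilbert}), the group generated by these automorphisms is defined by the following relations:
\begin{enumerate}
\item[(R1)] $\mu_i(c)\,\mu_i(c')=\mu_i(cc')$, for $c$ and $c'$ in the same factor.
\item[(R2)] $[\mu_i(c),\mu_m(c')]=1$, for $c\in P_j$ and $c'\in P_l$ with $i\neq m$, $i\neq l$, and $m\neq j$.
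\item[(R3)] $[\mu_i(c)\,\mu_m(c),\mu_i(c')]=1$, for $c\in P_j$ and $c'\in P_m$ with $i,j,m$ distinct.
\end{enumerate}
We apply this to $\Phi_J$.  Here the generators include the automorphisms $\mu_0(\tau_j)$, which do not lie in~$M_J$.  Let $M'$ be the group presented by the other generators and the relations among them in this list.  We claim that $M'=M_J$.  It suffices to show that the full group retracts onto $M'$ by the rule
\[
\mu_0(\tau_j)\;\longmapsto\;\delta_j=\prod_{i\in J\setminus j}\mu_i(\tau_j).
\]

The factors of $\delta_j$ are commuting involutions, so (R1) is preserved.  For (R2) we need $\delta_j$ to commute with $\mu_m(\tau_l)$, where $m,l\in J$ and $m\neq j$.  This is clear if $l=j$.  Otherwise $\mu_m(\tau_l)$ commutes with $\mu_m(\tau_j)\,\mu_l(\tau_j)$ by~(R3), and with the other factors of $\delta_j$ by~(R2).  Relation (R3) with $i=0$ asks that $\prod_{l\neq j,m}\mu_l(\tau_j)$ commute with~$\delta_m$, which follows from the previous check.  Relation (R3) with $m=0$ asks that $\prod_{l\neq i,j}\mu_l(\tau_j)$ commute with $\mu_i(c')$ for $c'\in P$, which follows from~(R2).  This proves the claim.

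Since $P$ is finitely presented, so is $M_J$.  Finally, $M$ is the union of the groups~$M_J$, and each relation involves at most four sites.
\end{proof}

\begin{proposition}\label{prop:Hfp}
The group $H$ is finitely presented.
\end{proposition}
\begin{proof}
Let $E_J$ be the group generated by the commuting involutions $\mu_i(\tau_0)$ with $i\in J$, so that $M_J=M_J^+\rtimes E_J$.  For finite $J$, the group $M_J^+$ has finite index in $M_J$, and is therefore finitely presented.

Let $\widehat M$ be the colimit of the groups $M_J^+$ with $|J|\leq 4$.  Since $\mu_i(\tau_0)$ centralizes $M_J$ when $i\notin J$, the group $E_I$ acts on each $M_J^+$, and hence on~$\widehat M$.  By Lemma~\ref{lem:presentation}, the maps $M_J\to\widehat M\rtimes E_I$ combine to give an inverse to the natural map $\widehat M\rtimes E_I\to M$.  Therefore $\widehat M=M^+$.

Choose representatives for the finitely many $\Theta$-orbits of sets $J$ with $|J|\leq 4$.  Then $H$ is presented by $\Theta$ and the corresponding groups $M_J^+$, with two further kinds of relations.  The first kind says that $\Theta_J$ centralizes~$M_J^+$.  The second kind identifies, for each $J'\subset J$, the subgroup $M_{J'}^+\leq M_J^+$ with a $\Theta$-conjugate of one of the representatives.  All of these groups are finitely generated, so finitely many relations suffice.
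\end{proof}

\begin{proposition}\label{prop:torsionH}
If $H$ has an element of prime order $p$, then so does~$G$.
\end{proposition}
\begin{proof}
Suppose that $\alpha\in H$ has order $p$, but that $G$ has no element of order~$p$.  Since $\Theta$ is torsion-free, $\alpha\in M_J^+$ for some finite set $J$, and we may assume that $|J|\geq 2$.

Consider the minimal $\Phi_J$-trees with trivial edge stabilizers, whose nontrivial vertex stabilizers are the conjugates of $P$ and of the~$\langle\tau_j\rangle$.  By Guirardel and Levitt~\cite{guirardel-levitt}, these trees are the vertices of a contractible, finite-dimensional complex on which $\mathrm{Out}(\Phi_J)$ acts.  An automorphism of prime order of such a complex has a fixed point.  We therefore obtain such a tree $\mathcal{T}$, together with an automorphism $\tilde\alpha$ of $\mathcal T$ satisfying $\tilde\alpha(ux)=\alpha(u)\,\tilde\alpha(x)$.  Note that $\tilde\alpha^p$ fixes every vertex with nontrivial stabilizer, so it is the identity.

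The quotient $\mathcal T/\Phi_J$ is a finite tree with one labeled vertex for each free factor, and all of its leaves are labeled.  Since $\alpha$ preserves the conjugacy class of each factor, $\tilde\alpha$ acts trivially on the quotient.  Lift the quotient to a subtree $\mathcal F\subset\mathcal T$ containing the vertex $v_0$ whose stabilizer is~$P$.  The stabilizers of the labeled vertices of $\mathcal F$ generate~$\Phi_J$, and apart from $P$ they have order two.  Since $\alpha$ fixes $P$ pointwise and $\alpha\neq 1$, the map $\tilde\alpha$ fixes $v_0$ but does not fix all of~$\mathcal F$.

Let $e$ be an edge of $\mathcal F$ that is moved and is as close as possible to~$v_0$, and let $v$ be its endpoint nearer to~$v_0$.  Then $\tilde\alpha(e)=ae$ for some nontrivial $a$ in the stabilizer of~$v$.  Since $\alpha$ fixes this stabilizer pointwise, we have $e=\tilde\alpha^p(e)=a^pe$, and so $a$ has order~$p$.  By our assumption on $G$, it follows that $a$ is conjugate to $\tau_j$, where $j\in J\cup\{0\}$ is the label of~$v$.

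Now follow a path in $\mathcal F$ from $v$ through $e$ until it first reaches a labeled vertex~$v'$, say with label~$i$.  The intermediate vertices have trivial stabilizers, so $\tilde\alpha$ agrees with $a$ along this path.  Thus $\alpha$ acts on the stabilizer of $v'$ as conjugation by~$a$.  Since $i\neq 0$ and $i\neq j$, this gives $\epsilon_i(\alpha)=1$, contradicting $\alpha\in M^+$.
\end{proof}

\bigskip
\section{A Highly Transitive Action}

\begin{definition}
A \newword{state} is a homomorphism $\rho\colon\Phi\to W$ such that:
\begin{enumerate}
\item $\rho(g)=(g,g)$ for all $g\in G$, and $\rho(\tau_0)=\tau$.
\item $\rho(\tau_i)\in\Omega$ for every site $i$.
\item $\rho(\tau_i)=b(i)$ for all but finitely many sites $i$.
\end{enumerate}
We call $\rho(\tau_i)$ the \newword{value} of $\rho$ at $i$, and the set of sites where it differs from $b(i)$ the \newword{support} of~$\rho$.
\end{definition}

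Let $S$ be the set of states, which is countably infinite.  Both $H$ and $M$ act on $S$ on the right, by $\rho h=\rho\circ h$.  In particular, $\mu_i(u)$ conjugates the value at $i$ by $\rho(u)$, and leaves the other values alone.  Note that states preserve parity.

\begin{lemma}\label{lem:faithful}
The action of $H$ on $S$ is faithful, and $G$ embeds into the stabilizer of a state.
\end{lemma}
\begin{proof}
Let $J$ be finite.  The even subgroup of $\Phi_J$ is the free product of $G$ with the free group on the elements $\tau_j\tau_0$, for $j\in J$.  Since $G*\Z*\Z\leq X$, we can choose $x_j\in X$ that freely generate a free product with~$G$.  A state with the values $(x_j,x_j^{-1})\tau$ on $J$ is then injective on~$\Phi_J$, as we see by looking at the first coordinate of~$B$.  Thus the states separate the elements of~$\Phi$, and the action is faithful.  Finally, $\mu_i(G)\leq H$ fixes any state whose value at $i$ is~$\tau$.
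\end{proof}

Fix $n\geq 1$, and let $L\leq W^n$ be the group of tuples whose coordinates all have the same parity.  This group is finitely presented, since it contains $B^n$ with index two.  We regard an $n$-tuple of states as a single homomorphism $\rho\colon\Phi\to L$, with values in $\Omega^n$.  We say that $\rho$ is \newword{generating} if its values generate~$L$.

\begin{proposition}\label{prop:transitive}
An $n$-tuple of states is generating if and only if the states are distinct.  The group $M^+$ acts transitively on generating $n$-tuples.
\end{proposition}
\begin{proof}
The states in a generating tuple are clearly distinct.  Conversely, suppose they are distinct, and let $L'$ be the group generated by the values.  This contains the diagonal copy of~$W$.  The projection of $L'$ to any two coordinates therefore contains an element $(y,1)$ with $1\neq y\in B$, and so it contains $B\times B$, since $B$ is a minimal normal subgroup of~$W$.  Thus, for any two coordinates, $L'\cap B^n$ has a subgroup that maps onto $B$ in the first and is trivial in the second.  Since $B$ is perfect, iterated commutators of these subgroups show that $L'$ contains each factor of~$B^n$.  Hence $L'=L$.

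Now let $\rho$ and $\rho'$ be generating tuples whose supports $A$ and $A'$ are disjoint.  The values of $\rho$ outside $A'$ generate~$L$, and $B^n$ is transitive on~$\Omega^n$.  So we can use automorphisms $\mu_i(u)$, with $i\in A'$ and $u\in\Phi_{I\setminus A'}$ even, to make $\rho$ agree with $\rho'$ on~$A'$.  The values outside $A$ now generate $L$, so in the same way we can make the tuples agree on~$A$.  If the supports are not disjoint, we pass through a third generating tuple whose support is disjoint from both.
\end{proof}

It remains to show that the stabilizer of a generating tuple is finitely generated.  We say that a generating tuple $\rho$ is \newword{redundant} if each of its values occurs at four or more sites.  A \newword{loop} at $\rho$ is an automorphism $\mu_i(u)$, with $u$ even, that fixes~$\rho$.

\begin{lemma}\label{lem:loops}
If $\rho$ is redundant, then the loops at $\rho$ lie in a finitely generated subgroup of $\stab_H(\rho)$.
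\end{lemma}
\begin{proof}
Let $A$ be the support of $\rho$, and say that two sites are \newword{twins} if they have the same value.  Fix a finite presentation for $L$ whose generators are the values of~$\rho$.  For each element $c$ of a finite generating set for $P$, fix a word $w_c$ in these values that represents~$\rho(c)$.  The following elements of $\ker(\rho)$ will be called \newword{basic}:
\begin{enumerate}
\item The elements $\tau_j\tau_{j'}$, where $j$ and $j'$ are twins.
\item The elements obtained from a relator of $L$, or from some $c^{-1}w_c$, by choosing one site $j$ for each value and replacing that value by~$\tau_j$.
\end{enumerate}
A basic element involves at most two sites with any given value.  Let $U$ be the subgroup of $\stab_H(\rho)$ generated by $\Theta_A$ and all of the $\mu_i(r)$, where $r$ is basic and does not involve~$i$.  These $\mu_i(r)$ fall into finitely many $\Theta_A$-conjugacy classes, so $U$ is finitely generated.  Let
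\[
N_i \;=\; \{u\in\Phi_{I\setminus i} \mid \mu_i(u)\in U\}.
\]

We claim that $vrv^{-1}\in N_i$ whenever $r$ is basic, $v$ is a word in the letters $\tau_j$ with $j\in I$, and neither involves~$i$.  We prove this for all $i$ at once, by induction on the length of~$v$.  It holds if $v$ is empty.  Otherwise, replacing a letter of $v$ by a twin other than $\tau_i$ multiplies $v$ on the left by an element $v_1\tau_{j'}\tau_jv_1^{-1}$, where $v_1$ is shorter than~$v$.  This element lies in $N_i$ by induction, so the replacement does not affect the claim.  By redundancy, we may therefore assume that $v=\tau_mv'$, where neither $v'$ nor $r$ involves~$m$.  Let $m'$ be a twin of $m$ distinct from $m$ and~$i$, and let $u=v'rv'^{-1}$.  By induction, $u\in N_i$ and $u\in N_m$.  By~\eqref{eq:conj},
\[
\mu_m(u)\,\mu_i(\tau_m\tau_{m'})\,\mu_m(u)^{-1} \;=\; \mu_i(u^{-1}\tau_mu\,\tau_{m'}),
\]
so $u^{-1}\tau_mu\,\tau_{m'}\in N_i$.  Multiplying on the left by $u$ and on the right by $\tau_{m'}\tau_m$ gives $\tau_mu\tau_m\in N_i$, which proves the claim.

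Let $\Psi$ be the subgroup generated by the $\tau_j$ with $j\in I\setminus i$, and let $N'\leq N_i$ be generated by the elements in the claim.  Then $\Psi$ normalizes~$N'$, so $N'\Psi$ is a subgroup.  It contains the generators of~$P$, so it is all of $\Phi_{I\setminus i}$.  Moreover $N'$ contains $\Psi\cap\ker(\rho)$, by our choice of relators.  Hence $N'=\Phi_{I\setminus i}\cap\ker(\rho)$.

Finally, $\mu_i(u)$ is a loop if and only if $\rho(u)$ lies in the centralizer of $\rho(\tau_i)$ in~$B^n$.  This centralizer is isomorphic to $X^n$, and so is finitely generated.  It therefore suffices to enlarge $U$ by finitely many loops for each of the finitely many $\Theta_A$-orbits of sites.
\end{proof}

\begin{lemma}\label{lem:schreier}
Let $\rho$ be an $n$-tuple of states, and let $A'$ and $J$ be disjoint finite sets of sites with $\rho(\Phi_{A'})=L$.  Then every $h\in M_J^+$ that fixes $\rho$ is a product of loops at~$\rho$.
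\end{lemma}
\begin{proof}
Write $h=m_1\cdots m_l$, where each $m_j$ has the form $\mu_i(c)$ with $i\in J$ and $c\in\Phi_{J\setminus i}$.  The groups $\mu_i(\Phi_{A'})$ for $i\in J$ commute with one another.  We define elements $t_j$ of their product such that $\rho t_j=\rho m_1\cdots m_j$, starting with $t_0=1$.  If $m_j=\mu_i(c)$, choose $u\in\Phi_{A'}$ with $\rho(u)=(\rho t_{j-1})(c)$, and let $t_j=t_{j-1}\,\mu_i(u)$.  Note that $u$ and $c$ have the same parity.

Write $t_{j-1}=\mu_i(a)\,t'$, where $t'$ is the product of the factors at the other sites.  By~\eqref{eq:conj},
\[
t_{j-1}\,m_j\,t_j^{-1} \;=\; t_{j-1}\,\mu_i(cu^{-1})\,t_{j-1}^{-1} \;=\; \mu_i\bigl(a\,t'(cu^{-1})\,a^{-1}\bigr).
\]
This element fixes $\rho$, so it is a loop.  The product of these $l$ loops is $ht_l^{-1}$.  Hence $t_l$ fixes $\rho$ and lies in $M^+$, so each of its factors is also a loop.
\end{proof}

\begin{proposition}\label{prop:stabilizer}
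The stabilizer in $H$ of a generating $n$-tuple is finitely generated.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:transitive}, we may assume that the tuple $\rho$ is redundant.  Let $A$ be a finite set of sites that contains the support of $\rho$ and satisfies $\rho(\Phi_A)=L$.  Choose a finite set $A'$ disjoint from $A$, with one site for each value of~$\rho$, and choose even elements $u_i\in\Phi_A$ so that
\[
\rho'=\rho\kappa, \qquad\text{where}\qquad \kappa=\prod_{i\in A'}\mu_i(u_i),
\]
takes each of these values on~$A'$.  Then $\rho'$ is also redundant.  By Lemma~\ref{lem:loops}, there are finitely generated groups $U\leq\stab_H(\rho)$ and $U'\leq\stab_H(\rho')$ containing the loops at $\rho$ and $\rho'$, respectively.  Let $U''$ be the finitely generated subgroup of $\stab_H(\rho)$ generated by $U$, $\kappa U'\kappa^{-1}$, and~$\Theta_A$.

We claim that $U''$ contains every $h\in M^+$ that fixes~$\rho$.  After conjugating by an element of $\Theta_A$, we may assume that $h\in M_J^+$, where $J$ is finite, contains $A$, and is disjoint from~$A'$.  Since $\rho'$ agrees with $\rho$ outside $A'$, the element $h$ also fixes~$\rho'$.  Then $h\in U'$ by Lemma~\ref{lem:schreier}.  On the other hand, \eqref{eq:conj} gives
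\[
h\kappa h^{-1}\kappa^{-1} \;=\; \prod_{i\in A'}\mu_i\bigl(h(u_i)\,u_i^{-1}\bigr),
\]
which is a product of loops at $\rho$, because $\rho\circ h=\rho$.  Therefore
\[
h\;=\;(h\kappa h^{-1}\kappa^{-1})(\kappa h\kappa^{-1})\;\in\; U''.
\]

Since $M^+$ is transitive on generating tuples, $\stab_H(\rho)$ surjects onto~$\Theta$.  So it is generated by $U''$ together with lifts of finitely many generators of~$\Theta$.
\end{proof}

Theorem~\ref{thm:action} now follows from Lemma~\ref{lem:faithful} and Propositions~\ref{prop:Hfp}, \ref{prop:torsionH}, \ref{prop:transitive}, and~\ref{prop:stabilizer}.

\bigskip
\section{The Embedding Theorem}

Combining Theorems~\ref{thm:dendrite} and~\ref{thm:action} gives the following result.

\begin{theorem}\label{thm:transfer}
Let $G$ be a finitely presented group such that $G*\Z*\Z$ embeds into a finitely presented simple group.  Then $G$ embeds into a finitely presented simple group that has an element of prime order $p$ only if $G$ does.\qed
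\end{theorem}

To deduce Theorem~\ref{thm:main}, we use two results from the literature.
\begin{enumerate}
\item Every finitely generated group with solvable word problem embeds into a finitely presented simple group.  This is the Boone--Higman conjecture, which is proved in~\cite{openai} in the stronger form where the simple group has type~$F_\infty$.\smallskip
\item Every finitely generated group $G$ with solvable word problem embeds into a finitely presented group $G_1$ with solvable word problem.  This is due to Clapham~\cite{clapham}.  In the proof of Aanderaa and Cohen~\cite{aanderaa-cohen}, the group $G_1$ is built from $G$ and free groups by finitely many direct products, free products, and HNN extensions.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Embed $G$ into a group $G_1$ as in~(2).  None of the operations used to build $G_1$ introduces torsion of a new prime order, so $G_1$ has an element of prime order $p$ only if $G$ does.  The group $G_1*\Z*\Z$ has solvable word problem, so by~(1) it embeds into a finitely presented simple group.  Now apply Theorem~\ref{thm:transfer} to~$G_1$.
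\end{proof}

\begin{remark}
For many groups $G$, neither (1) nor (2) is needed.  For example, if $G$ is hyperbolic, then so is $G*\Z*\Z$.  It follows from~\cite{bbmz} and Theorem~\ref{thm:transfer} alone that every torsion-free hyperbolic group embeds into a torsion-free finitely presented simple group.
\end{remark}

\begin{remark}
We do not know whether the simple group in Theorem~\ref{thm:main} can always be chosen to have type~$F_\infty$.  The descending links in Proposition~\ref{prop:Dfp} become arbitrarily highly connected, but we have no information about the higher finiteness properties of the stabilizers~$H_A$.
\end{remark}

\bigskip
\end{document}
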